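# The Solitons Approached by the Positively Curved Ricci Flow on $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a complete metric on $\mathbb R^3$ with bounded positive sectional curvature and more than linear volume growth, we determine which kind of soliton the Ricci flow approaches at time infinity. Rescaled at any fixed point, the flow converges to the Bryant soliton if and only if the asymptotic cone of the initial metric is a ray. If the cone is two-dimensional, the flow approaches flying wings of comparable angle outside a set of times of finite logarithmic measure, and the initial volume growth determines the size of its curvature. No symmetry, noncollapsing, or closeness to a soliton is assumed.

---

On $\mathbb R^3$, let $g(0)$ be a complete metric whose sectional curvature $K$ is positive and bounded, and let $g(t)$ be Shi's solution [Sh] of
$$\frac{\partial}{\partial t}g=-2\,\mathrm{Ric}.\tag{*0}$$
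We write $R$ for the scalar curvature, and $d_t$, $B_t$, $\mathrm{vol}_t$ for distances, balls and volumes in $g(t)$. Fix a point $p$ and put $V(r)=\mathrm{vol}_0B_0(p,r)$. Two invariants of $g(0)$ will be used:

(a) the *aperture* $\theta\in[0,\pi)$, given by
$$2\sin\frac\theta2=\lim_{r\to\infty}\frac{\operatorname{diam}\partial B_0(p,r)}{r};$$

(b) the *volume ratio* $\nu=\lim_{r\to\infty}V(r)/r^3$.

Both quotients are nonincreasing in $r$. The asymptotic cone is a ray if $\theta=0$, two-dimensional if $\theta>0$ and $\nu=0$, and three-dimensional if $\nu>0$.

A steady gradient soliton is a metric with $\mathrm{Ric}=\nabla^2f$. By Lai [La2], a positively curved one on $\mathbb R^3$ is either the Bryant soliton, which has aperture zero, or a *flying wing*, which is asymptotic to a sector of angle in $(0,\pi)$. Flying wings were constructed in [La1]. Far from their two edges they look like the flat $\mathbb R^2\times S^1$. We count the product of the cigar with a line as the flying wing of angle $\pi$.

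For positively curved metrics on $\mathbb R^2$, L.-F. Wu [W] showed that the flow approaches a cigar when the circumference at infinity is finite, and a flat metric when the aperture is positive. She was responding to the following question.

**Question** (Hamilton, see [W]). For which manifolds does the Ricci flow tend to a nontrivial soliton?

In dimension three, Cabezas-Rivas and Wilking [CW] showed that the flow is immortal exactly when $V(r)/r$ is unbounded. If $\nu>0$, it approaches expanding solitons by Schulze and Simon [SS]. If $\nu=0$, a suitably chosen sequence of rescalings converges to some steady soliton [Ha3, CW], but that argument does not say which one. Finite-time singularities of rotationally symmetric flows are treated in [Z, DG]. The obstacle at time infinity is that Perelman's noncollapsing constant degenerates as $t\to\infty$, and collapsed limits do occur.

Adapting Wu's term, we say that the flow has *weak modified convergence* at $p$ if, for every sequence $t_j\to\infty$, a subsequence of $(\mathbb R^3,R(p,t_j)g(t_j),p)$ converges smoothly, in the pointed Cheeger–Gromov sense, to a complete manifold. We call these manifolds the *limits*.

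**Main Theorem.** *Let $g(0)$ be a complete metric on $\mathbb R^3$ with bounded positive sectional curvature and with $V(r)/r$ unbounded. Then the flow exists for all time and has weak modified convergence at every point $p$.*

1. *If $\theta=0$, then $(\mathbb R^3,R(p,t)g(t),p)$ converges as $t\to\infty$ to the Bryant soliton, based at its tip.*
2. *If $\theta>0$ and $\nu=0$, no limit is the Bryant soliton. There is a set $E\subset[1,\infty)$ with $\int_E dt/t<\infty$ such that every limit along times outside $E$ is a flying wing, based at a maximum point of $R$, whose angle $\theta'$ satisfies $\theta\le\theta'\le C\theta$. Moreover, for all large $t$,*
$$c_0\le \frac{V(L)}{tL}\le C,\qquad\text{where } L=t\sqrt{R(p,t)}.$$
*Here $C$ is universal, and $c_0>0$ depends only on the asymptotic cone.*
3. *If $\nu>0$, every limit is an expanding gradient soliton.*

Part 3 is the theorem of [SS] and is included to complete the list. In part 2, growth $V(r)\asymp r^{2+\alpha}$ with $0\le\alpha<1$ gives $R(p,t)\asymp t^{-2\alpha/(1+\alpha)}$. The case $\alpha=0$ corresponds to Wu's finite circumference, and there no rescaling is needed.

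The proof rests on five lemmas. In them, a *flow* is a complete solution of (*0) on $\mathbb R^3\times[0,T)$ with $K>0$ and with curvature bounded on compact time intervals. The letters $c,C$ denote positive universal constants.

**Lemma 1 (Harnack inequality).** *For all $x,y$ and $0<s<t$,*
$$\frac st\,R(y,s)\le R(x,t)+\frac{d_s(x,y)^2}{(t-s)^2},\tag{*1}$$
$$d_t(x,y)\le d_0(x,y)\le d_t(x,y)+Ct\Big(R(x,t)+R(y,t)+\frac1t\Big)^{1/2}.\tag{*2}$$

The usual integrated Harnack inequality controls the earlier curvature out to distance $\sqrt{t-s}$. Inequality (*1), which is sharp on the cigar, controls it out to a distance proportional to $t-s$.

**Lemma 2 (Long time existence).** *If $V(r)/r$ is unbounded, the flow extends to $[0,\infty)$.*

This is the result of [CW], except that we also need the curvature to stay bounded on compact time intervals.

Let $\ell(x,t)\in(0,\infty]$ be the length of a shortest nonconstant geodesic loop at $x$ in $g(t)$. Call a ball of radius $r$ *$a$-wide* if, for every $\mu\in(0,r]$, it contains at least $a(r/\mu)^2$ points at mutual distances at least $\mu$.

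**Lemma 3 (Geometry near a short loop).** *There are universal constants $a,\varepsilon_0,C_0>0$ with the following property. Suppose that*
$$\ell(x,t)\le\lambda,\quad r\ge\frac{\lambda}{\varepsilon_0},\quad t\ge\frac{\lambda^2}{\varepsilon_0},\quad R(\cdot,t)\le\frac{\varepsilon_0}{\lambda^{2}}\ \text{ on }B_t(x,20r).\tag{*3}$$
*Then:*

1. *$B_t(x,r)$ is $a$-wide.*
2. *A shortest geodesic loop at $x$ has infinite order in $\pi_1(B_t(x,5r))$.*
3. *$R(\cdot,t)\le C_0(r^{-2}+t^{-1})$ on $B_t\big(x,\tfrac14\min\{r,\sqrt t\}\big)$.*

Call $(x,t)$ *$(\varepsilon,\lambda)$-thin* if $g(t)$ has a geodesic loop of length $\lambda$ at $x$, $\lambda^2\le\varepsilon t$, and $R(\cdot,t)\le\varepsilon\lambda^{-2}$ on $B_t(x,2\lambda)$.

**Lemma 4 (Persistence of short loops).** *There are universal constants $\varepsilon_1,\eta,L_0>0$ such that, if $(x,t)$ is $(\varepsilon_1,\lambda)$-thin, then (\*3) holds at $(x,t/2)$, with $L_0\lambda$ in place of $\lambda$ and with $r=\eta t/\lambda$.*

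The scheme behind Lemma 4 is due to Lai [La2], who used it on steady solitons. Backward in time the edges recede linearly, so Perelman's estimate on a local cover makes the curvature integrable in time. Here (*1) and Lemma 3 replace the soliton structure.

**Lemma 5 (Noncollapsing).** *There is a universal $\varepsilon_2\in(0,\tfrac14]$ such that the following hold for every immortal flow, every $p$ and every $\theta_1>\theta$, once $t$ is large.*

1. *$(p,t)$ is not $(\varepsilon_2,\lambda)$-thin for any $\lambda$.*
2. *If $(x,t)$ is $(\varepsilon_2,\lambda)$-thin, then*
$$\theta_1\Big(1+\lambda\sqrt{R(p,t)}+\frac{\lambda\,d_t(p,x)}{t}\Big)\ge c.\tag{*4}$$

The next example shows that part 1 of the Main Theorem covers collapsed initial data.

**Example.** Consider the hypersurface $|z|^2+2e^{-h(y)}\cosh x=1$ in $\mathbb R^4$, where $x\in\mathbb R$, $y>0$, $z\in\mathbb R^2$, and $h(y)=\sqrt y$ or $h(y)=ky$ with $k>0$. It is strictly convex with bounded curvature. Along $x=0$, $y\to\infty$, it converges to the flat $\mathbb R^2\times S^1$.

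For $h=\sqrt y$ we have $\theta=0$ and $V(r)\asymp r^{3/2}$, so the rescaled flow converges to the noncollapsed Bryant soliton. For $h=ky$ we have $\theta=2\arctan k$ and $V(r)\asymp r^2$, so the flow approaches flying wings without rescaling.

Two points in part 2 remain undecided: whether $E$ can be taken empty, and whether $\theta'=\theta$ when $V(r)\asymp r^2$.

Besides comparison geometry, Shi's estimates and Hamilton's compactness theorem, the proofs use the following results.

**(T1)** [GM, CG] A complete noncompact manifold with $K>0$ is diffeomorphic to Euclidean space, has no closed geodesic, and has injectivity radius at least $\pi/\sqrt{\sup K}$. Large balls about a fixed point are contractible, since the distance function has no critical points outside a compact set.

**(T2)** [Ha1] On a flow, $\partial_tR+R/t+2\langle\nabla R,X\rangle+2\,\mathrm{Ric}(X,X)\ge0$ for every vector $X$. In particular, $tR$ is nondecreasing at each point.

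**(T3)** [Pe, 11.6; KL, Corollary 45.1] Consider a possibly incomplete three-dimensional solution of (*0) on $[t-r^2,t]$ with $K\ge0$. If $B_t(x,r)$ is relatively compact and has volume at least $wr^3$, then $R(\cdot,t)\le C(w)r^{-2}$ on $B_t(x,r/4)$.

**(T4)** [Pe, proof of 11.7; KL, proof of Theorem 46.1] Consider a complete three-dimensional solution on $[t',t]$ with $K\ge0$ and $R(\cdot,s)\le2R(\cdot,t)$, which is $\kappa$-noncollapsed on scales at most $1$. Then $g(t)$ has bounded curvature. (Otherwise point selection and splitting produce arbitrarily small necks in $g(t)$, which $K\ge0$ forbids.)

**(T5)** [Pt1] On a complete three-manifold with $K\ge0$, we have $\int_{B(x,r)}R\le Cr$.

**(T6)** [Br] A noncompact three-dimensional $\kappa$-solution is the Bryant soliton, the shrinking round cylinder, or a quotient of that cylinder.

**(T7)** [Ha2] A complete, simply connected, eternal solution with bounded positive curvature operator, on which $R$ attains its space-time maximum, is a steady gradient soliton.

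**(T8)** [La2, Theorems 1.5 and 1.6] Along its edges, a flying wing of angle $\theta'$ with $\max R=1$ converges to the product of a line and a cigar with $\max R=\sin^2(\theta'/2)$.

**Proof of Lemma 1.** Taking $X=\gamma'/2$ in (T2), we get along any path $\gamma(\tau)$, $\tau\le t$,
$$\frac d{d\tau}\big(\tau R(\gamma(\tau),\tau)\big)\ge-\frac t2\,\mathrm{Ric}(\gamma',\gamma').$$
Let $\sigma:[0,1]\to\mathbb R^3$ be a $g(s)$-minimal geodesic from $y$ to $x$, of length $d$, and let $h=(t-s)/2$. For $b\in[s,s+h]$, use the path that waits at $y$ until time $b$, traverses $\sigma$ during $[b,b+h]$, and then waits at $x$. This gives
$$sR(y,s)-tR(x,t)\le\frac t{2h}\int_0^1\mathrm{Ric}_{g(b+hu)}(\sigma'(u),\sigma'(u))\,du.$$
For each $u$, equation (*0) gives $\int_s^t\mathrm{Ric}_{g(\tau)}(\sigma'(u),\sigma'(u))\,d\tau\le d^2/2$. Averaging over $b$ therefore bounds the right side by $td^2/(4h^2)$. This is (*1).

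The first inequality in (*2) holds because $\mathrm{Ric}\ge0$. For the second, put $Q=R(x,t)+R(y,t)+1/t$ and
$$\rho(s)=\min\big\{(s/(tQ))^{1/2},\ (t-s)^{1/2}(s/t)^{1/4}\big\}.$$
By (*1), $R(\cdot,s)\le2\rho^{-2}$ on $B_s(x,\rho)\cup B_s(y,\rho)$. Perelman's distance estimate [Pe, 8.3(b)] then gives $\frac d{ds}d_s(x,y)\ge-C/\rho(s)$. Finally, $\int_0^tds/\rho\le 2t\sqrt Q+C\sqrt t$. ∎

By (*2), $d_0-d_t$ is bounded for each $t$. Hence every $g(t)$ has the same asymptotic cone and the same aperture as $g(0)$.

**Proof of Lemma 2.** Suppose that the maximal time $T$ is finite. As in [CW], (T5) and the inclusion $B_0(p,r)\subset B_t(p,r)$ give
$$\mathrm{vol}_tB_0(p,r)\ge V(r)-Ctr.\tag{*5}$$
Choose $r$ with $V(r)\ge2CTr$. Volume comparison and (T3) then bound $R(\cdot,t)$ on $B_t(p,A)$ for each $A$, uniformly for $t\in[T/2,T)$. By (*2), $B_0(p,A)\subset B_t(p,A)\subset B_0(p,A')$, with $A'$ independent of $t$. So the flow extends smoothly to time $T$, and $g(T)$ is complete.

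By (T1), $g(0)$ has bounded geometry, so Perelman's no local collapsing theorem applies up to time $T$. Now (T4) bounds the curvature of $g(T)$, and (T2) bounds it on $[T/2,T]$. Shi's theorem extends the flow past $T$, a contradiction. ∎

**Proof of Lemma 3.** We work in $g(t)$ and omit $t$ from the notation.

*Step 1. Lifting loops.* This is Klingenberg's argument. If $K\le\lambda^{-2}$ on $B(y,\lambda)$, then $\exp_y$ is nonsingular on the ball of radius $\lambda$. A loop at $y$ of length less than $\lambda$ lifts to a path from $0$ to a vector $v$ with $\exp_yv=y$. Call the loop *open* if $v\ne0$. Nonconstant geodesic loops are open, and every open loop has length at least $|v|\ge\ell(y)$.

Let the loop, its base point and the metric vary continuously, subject to these bounds. Then $v$ varies continuously. Since $\exp$ is a local diffeomorphism near $0$, an open loop stays open.

*Step 2. A lower volume bound.* Suppose that $\ell(y)\ge\lambda$, that $\rho\ge\lambda$, and that $K\le\lambda^{-2}$ on $B(y,\rho+\lambda)$. We claim that if $B(y,\rho)$ contains $N$ points at mutual distances at least $2\lambda$, then
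$$\mathrm{vol}\,B(y,\rho)\ge cN\lambda^3.\tag{*6}$$

Let $z$ be one of these points, and let $m$ be the midpoint of a minimal geodesic from $z$ to $y$. Since $K\ge0$, the gradient flow $\Phi_u$ of $\frac12d(z,\cdot)^2$ is $e^u$-Lipschitz [Pt2, §2.1]. As $u$ runs from $0$ to $\log2$, it moves $m$ along the geodesic to $y$. By Step 1, it would carry a geodesic loop at $m$ of length less than $\lambda/2$ to an open loop at $y$ of length less than $\lambda$. Hence $\ell(m)\ge\lambda/2$.

So the injectivity radius at $m$ is at least $\lambda/4$, and $\mathrm{vol}\,B(m,\lambda/4)\ge c\lambda^3$. By Toponogov's theorem, the $N$ midpoints are at mutual distances at least $\lambda$. This proves (*6).

*Step 3. Necks.* There is a universal $a>0$ with the following property. *If $B(y,\rho)$ is not $a$-wide, then there is a point $z$ with $d(y,z)=2\rho$ such that every loop in $B(z,\rho/2)$ is contractible in $B(y,4\rho)$.*

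Otherwise take counterexamples with $a_j\to0$ and $\rho=1$, converging to a noncompact Alexandrov space $X$. Suppose $\dim X\ge2$. Near a strained point, a pair of distance functions maps part of $B(y_j,1)$ onto a planar disc whose radius is independent of $j$ [BGP, §5]. This map is $2$-Lipschitz, so the balls are $a$-wide for a fixed $a>0$, a contradiction. Thus $X$ is a line or a half-line.

Let $b$ be the supremum of the Busemann functions of the rays from $y_j$. It is a convex, $1$-Lipschitz exhaustion [CG], and $b(\sigma(u))=u$ along any such ray $\sigma$. By [GS], $\{b>1\}$ is homeomorphic to $\{b=2\}\times(1,\infty)$, with $b$ as the second coordinate. Since $\mathbb R^3$ has one end and is simply connected at infinity, $W=\{1<b<3\}$ is connected and simply connected.

Put $z=\sigma(2)$, so that $B(z,1)\subset W$. For large $j$, every point of $\partial B(z,3/2)$ is close to $\sigma(1/2)$ or to $\sigma(7/2)$, and so lies outside $W$. Since $W$ is connected, $W\subset B(z,3/2)\subset B(y_j,4)$. Thus these are not counterexamples.

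*Step 4. The local model.* Call $y$ *$\delta$-flat* if $\ell=\ell(y)$ is finite, $t\ge\ell^2/\delta$, and $R\le\delta\ell^{-2}$ on $B(y,\ell/\delta)$. We claim that, as $\delta\to0$, the metrics $\ell^{-2}g$ based at $\delta$-flat points converge smoothly to $\mathbb R^2\times S^1$, with a circle of length $1$.

By (T2) and Shi's estimates, any sequence subconverges smoothly to a complete, orientable, noncompact flat manifold $Y\ne\mathbb R^3$.

Suppose that the soul of $Y$ is a surface. Then large balls in $Y$ are not $a$-wide, and a noncontractible loop of uniformly bounded length passes through every point. Step 3, applied to the approximating metrics at a large fixed radius, rules this out.

So $Y$ is the quotient of $\mathbb R^3$ by a screw motion. Suppose that its rotation is nontrivial. Then loops homotopic to the core geodesic that leave the unit tube around it are longer than the core by a definite amount. Minimizing length in the tube of radius $2$ produces a closed geodesic in the approximating metrics, contrary to (T1). This proves the claim.

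*Step 5. The circle fibration.* There is a universal $\delta_0$ with the following property. *If every point of a connected open set $U$ is $\delta_0$-flat, then a shortest geodesic loop at a point of $U$, if contained in $U$, has infinite order in $\pi_1(U)$.*

We use the simplest case of the Cheeger–Gromov fibration [ChG], which can be constructed directly. A closed curve near a model circle has exactly two eigenvalues of its normal Laplacian below $(\text{length})^{-2}$. Call it *balanced* if its curvature vector lies in the span of the corresponding eigensections. In the model, the linearization of this condition is $d^2/du^2$, mapping normal fields onto those of mean zero, with the constant fields as kernel. By the implicit function theorem, the balanced curves near the model circles form a smooth fibration, $C^1$-close to the model one. The condition is intrinsic, and the model circles of overlapping charts are close to the same shortest loops. So these fibrations agree on overlaps.

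The fibers meeting $\bigcup_{y\in U}B(y,\ell(y))$ form a connected open set $U'\supset U$, which is a circle bundle over a surface. Since $U'$ is noncompact, so is the surface, and its $\pi_2$ vanishes. Hence the fiber has infinite order in $\pi_1(U')$. Each shortest loop is homotopic in $U'$ to a fiber, and the assertion follows.

*Step 6. Induction on the radius.* Decreasing $\lambda$ only weakens the last three conditions in (*3). So we may assume $\lambda=\ell(x)=1$. Let $H$ be a large universal constant, to be fixed below, and choose $\varepsilon_0$ small in terms of $H$. Then every $y\in B(x,10r)$ with $\ell(y)\le H$ is $\delta_0$-flat.

Call $\rho\in[10H,r]$ *admissible* if $\ell\le H$ on $B(x,5\rho)$. By Step 4 at $x$, the radius $10H$ is admissible.

Let $\rho$ be admissible. Step 5 applies to $U=B(x,5\rho)$. In particular, no shortest loop at a point $z$ with $d(x,z)=2\rho$ is contractible in $U$. By Step 3, $B(x,\rho)$ is $a$-wide.

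Next we count lifts, following Milnor and Anderson [An]. Let $\tilde U$ be the universal cover of $U$, and let $\gamma$ be the deck transformation given by a shortest loop at $x$. It has infinite order and moves $\tilde x$ by at most $1$. Applying $\gamma^k$ for $0\le k\le\rho$ shows that each point of $B(x,\rho)$ has at least $\rho$ lifts in the relatively compact ball $\tilde B(\tilde x,2\rho)$. Therefore
$$\rho\,\mathrm{vol}\,B(x,\rho)\le\mathrm{vol}\,\tilde B(\tilde x,2\rho)\le C\rho^3.\tag{*7}$$

Suppose that some $y\in B(x,6\rho)$ has $\ell(y)>H$. The ball $B(y,7\rho)$ contains $B(x,\rho)$, and so contains at least $a(\rho/2H)^2$ points at mutual distances at least $2H$. By (*6), volume comparison and (*7),
$$c\,aH\rho^2\le\mathrm{vol}\,B(y,7\rho)\le13^3\,\mathrm{vol}\,B(x,\rho)\le C\rho^2.$$
Fix $H$ so large that this is impossible. Then $\min\{6\rho/5,r\}$ is admissible. By induction $r$ is admissible, which proves assertions 1 and 2.

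Finally, (*6) at $x$ with $\lambda=1$ gives $\mathrm{vol}\,B(x,r)\ge cr^2$. By (*7), $\mathrm{vol}\,\tilde B(\tilde x,2r)\ge cr^3$. Pull the flow back to $\tilde U$. Volume comparison and (T3), at the radius $\min\{r,\sqrt t\}$, give assertion 3. ∎

**Proof of Lemma 4.** Scale so that $\lambda=1$. Let $\Gamma$ be the given loop, regarded as a fixed curve, and let $l(s)$ be its length in $g(s)$. Since $K\ge0$, we have $\frac d{ds}\log l\ge-\frac12\max_\Gamma R$.

We choose the constants in the following order. Put $L_0=3e^{C_0}$. Choose $\eta$ with $3200\,\eta^2\le\frac12\varepsilon_0L_0^{-2}$. Choose $\Lambda$ with $2\eta\Lambda\ge L_0/\varepsilon_0$ and $4\eta^2\Lambda\ge1$. Finally choose $\varepsilon_1$ small in terms of all of these.

For $s\in[t-\Lambda,t]$, (T2) gives $R(\cdot,s)\le2\varepsilon_1$ on $B_t(x,2)$, which contains $B_s(x,2)$. Hence $l(s)<2$ on this interval, and $\Gamma$ stays open in the sense of Step 1 above.

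For $s\in[t/2,t-\Lambda]$, put $r(s)=2\eta(t-s)$. By (*1),
$$R(\cdot,s)\le2\varepsilon_1+3200\,\eta^2\le\varepsilon_0L_0^{-2}\quad\text{on }B_s(x,20r(s)).$$
Go backward in time from $t-\Lambda$. As long as $l(s)<L_0$, the loop $\Gamma$ stays open, so $\ell(x,s)\le L_0$. Thus (*3) holds at $(x,s)$, with $L_0$ in place of $\lambda$ and with radius $r(s)$. Assertion 3 of Lemma 3 applies along $\Gamma$ and gives
$$\log l(s)\le\log2+\frac{C_0}2\int_{t/2}^{t-\Lambda}\Big(\frac1{4\eta^2(t-u)^2}+\frac1u\Big)du\le\log2+C_0.$$
So $l(s)\le\frac23L_0$, and the argument continues down to $s=t/2$, where $r(s)=\eta t$. ∎

**Proof of Lemma 5.** Take $\varepsilon_2\le\min\{\varepsilon_1,\frac14\}$, and let $(x,t)$ be $(\varepsilon_2,\lambda)$-thin. Put $s=t/2$ and $r=\eta t/\lambda$. Then $r\ge\eta\sqrt t$, so $r$ is large when $t$ is. By Lemma 4, the conclusions of Lemma 3 hold at $(x,s)$.

Suppose first that $x=p$. A shortest $g(s)$-loop at $p$ has length at most $L_0\lambda$. By (*1) and $\lambda^2\le\varepsilon_2t$, we have $R(\cdot,s)\le C\varepsilon_2\lambda^{-2}$ along it. By (*2), it lies in $B_0(p,C\sqrt{\varepsilon_2}\,t/\lambda)$. Fix $\varepsilon_2$ with $C\sqrt{\varepsilon_2}<\eta$. The loop then lies in $B_0(p,r)$, which is contractible for large $t$ and is contained in $B_s(p,r)$. This contradicts assertion 2 of Lemma 3 and proves part 1.

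Now let $x$ be arbitrary. Since $R(\cdot,s)\le\lambda^{-2}$ on $B_s(x,r)$, (*2) gives $B_s(x,r)\subset B_0(x,C_1r)$, with $C_1$ universal. Put $\rho=d_0(p,x)+C_1r$ and $\mu=2\theta_1\rho$. Once $\rho$ is large, the definition of $\theta$ gives
$$d_0(y,z)\le|d_0(p,y)-d_0(p,z)|+\theta_1\rho\qquad\text{for }y,z\in B_0(p,\rho).$$
So $B_0(x,C_1r)$ contains at most $1+4C_1r/\mu$ points at mutual $g(0)$-distances at least $\mu$.

On the other hand, $B_s(x,r)$ is $a$-wide and $d_0\ge d_s$. If $\mu\le r$, it follows that $a(r/\mu)^2\le1+4C_1r/\mu$. In every case, then, $\theta_1\rho\ge cr$. By (*2) again,
$$\rho\le d_t(p,x)+Ct\sqrt{R(p,t)}+Ct/\lambda.$$
These two inequalities give (*4). ∎

**Proof of the Main Theorem.** The flow is immortal by Lemma 2.

*Weak modified convergence.* Let $D=D(t)$ be the largest number at most $\sqrt t$ such that $R(\cdot,t)\le D^{-2}$ on $B_t(p,D)$. By part 1 of Lemma 5, for large $t$,
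$$\ell(p,t)\ge\sqrt{\varepsilon_2}\,D,\qquad\text{hence}\qquad\mathrm{vol}_tB_t(p,D)\ge cD^3.\tag{*8}$$
Volume comparison and (T3) give $R(\cdot,t)\le C(A)D^{-2}$ on $B_t(p,AD)$ for every $A$. By (T2), the same holds on this set during $[t/2,t]$, with twice the constant. So along any sequence $t_j\to\infty$, the flows rescaled by $D(t_j)^{-2}$ subconverge smoothly at $p$ to a complete solution.

In that solution $R$ is positive at the base point at the final time. If $D=\sqrt t$ along the sequence, this holds because $tR(p,t)$ is nondecreasing. Otherwise $R=1$ somewhere in the closed unit ball, and the strong maximum principle applies. Hence $R(p,t)D(t)^2$ stays between two positive constants, and weak modified convergence follows.

If $\nu>0$, then $tR(p,t)$ has a finite positive limit and part 3 is [SS, Theorem 1.2]. Conversely, suppose that $tR(p,t)$ is bounded. Then $D\asymp\sqrt t$, and (*2) puts $B_t(p,D)$ inside a $g(0)$-ball about $p$ of radius $O(\sqrt t)$. So (*8) forces $\nu>0$.

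From now on $\nu=0$, and therefore $tR(p,t)\to\infty$. With $Q_j=R(p,t_j)$, the flows $Q_jg(t_j+s/Q_j)$ subconverge to a complete ancient solution $(Y,g_\infty(s),p)$, $s\le0$. It has $K\ge0$, $\partial_sR\ge0$ and $R(p,0)=1$.

*Part 1.* We first show that $Y$ is $\kappa$-noncollapsed on all scales, for a universal $\kappa$. Suppose that $R\le\frac12\rho^{-2}$ on a ball of radius $\rho$ in $g_\infty(s)$ whose volume is less than $\kappa\rho^3$. If $\kappa$ is small, the approximating centers $x_j$ at the times $t_j'=t_j+s/Q_j$ have small injectivity radius. So they are $(\varepsilon_2,\lambda_j)$-thin, with $\lambda_j\le\rho\,Q_j^{-1/2}$.

Then $\lambda_j\sqrt{R(p,t_j')}$ stays bounded, and $\lambda_jd_{t_j'}(p,x_j)/t_j'\to0$. Since $\theta=0$, we may take $\theta_1$ as small as we like in (*4), a contradiction.

By (T4), $Y$ is a $\kappa$-solution. By (T6), it is the Bryant soliton, the cylinder, or a quotient of the cylinder. To single out the tip of the Bryant soliton, we use the monotonicity of $tR$ at a fixed point, as in [SS]. Put
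$$\delta(t)=\frac{\partial_t(tR)}{tR^2}(p,t)=-t\,\frac d{dt}\frac1{tR(p,t)}\ge0.$$
Then $\int_1^\infty\delta\,dt/t<\infty$, so $\liminf\delta=0$.

Also, $\delta(t_j+s/Q_j)$ converges locally uniformly to $\delta_\infty(s)=(\partial_sR/R^2)(p,s)$. On the cylinder and its quotients, $\delta_\infty\equiv1$. On the Bryant soliton, $\partial_sR=2\,\mathrm{Ric}(\nabla f,\nabla f)$. So $\delta_\infty\equiv0$ if $p$ is the tip. Otherwise $\delta_\infty>0$ everywhere, and $\delta_\infty(s)\to1$ as $s\to-\infty$, because $p$ drifts out along the asymptotically cylindrical end.

Suppose that $\limsup\delta>\delta_*$ for some $\delta_*\in(0,1)$. Choose $\bar t_j\to\infty$ with $\delta(\bar t_j)\to0$, and let $t_j$ be the first later time with $\delta(t_j)=\delta_*$. A limit along $t_j$ has $\delta_\infty(0)=\delta_*$. So it is the Bryant soliton, and $p$ is not its tip.

Pass to a subsequence with $Q_j(t_j-\bar t_j)\to A\in[0,\infty]$. If $A<\infty$, then $\delta_\infty(-A)=0$. If $A=\infty$, then $\delta_\infty\le\delta_*$ on $(-\infty,0]$. Both are impossible. Hence $\delta(t)\to0$, and every limit is the Bryant soliton based at its tip, with $R=1$ there. This proves part 1.

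*Part 2: the limits.* Every $g(t)$ has aperture $\theta$, so $\operatorname{diam}\partial B_t(p,r)\ge2r\sin(\theta/2)$ for all $r$. This inequality is scale invariant. So every limit has aperture at least $\theta$ and is not the Bryant soliton.

Put $u=\log t$ and $\varphi(u)=1/(tR(p,t))$, which decreases to $0$. Choose $u_k\to\infty$ with $u_k\ge0$ and $\varphi(u_k)\le4^{-k}$. By the rising sun lemma, the set
$$E_k=\{u\ge u_k:\ \varphi(u)-\varphi(u+h)>2^{-k}h\ \text{ for some }h>0\}$$
has measure at most $2^{-k}$. Let $E=\{t:\log t\in\bigcup_kE_k\}$. Then $\int_Edt/t<\infty$.

Let $t_j\to\infty$ with $t_j\notin E$, and fix $A>0$. The interval $[t_j,t_j+A/Q_j]$ has logarithmic length at most $A\varphi(\log t_j)$. So $R(p,\cdot)\le(1+o(1))Q_j$ on it. By (*1), the rescaled flows satisfy
$$R(y,s)\le(1+o(1))\Big(1+\frac{d_s(p,y)^2}{(A-s)^2}\Big)\qquad\text{for each }s<A.$$
Since $A$ is arbitrary, the limit extends to an eternal solution with $R\le1=R(p,0)$.

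If this solution has $K>0$, it is a steady gradient soliton by (T7), and hence a flying wing. Otherwise the strong maximum principle splits a line off its universal cover, and the other factor is the cigar by (T7). A nontrivial quotient of this product by a free action lies within bounded distance of a ray, and so has aperture zero. Hence $Y$ is the product itself. In both cases $Y$ is a flying wing of angle $\theta'\ge\theta$.

A cigar with $\max R=\sin^2(\theta'/2)$ has circumference $4\pi/\sin(\theta'/2)$ at infinity, and its curvature tends to zero there. So by (T8), $Y$ has a point $x$ with a geodesic loop of length $\lambda\le5\pi/\sin(\theta'/2)$ and with $R<\frac12\varepsilon_2\lambda^{-2}$ on $B(x,3\lambda)$. For large $j$ the approximating points are $(\varepsilon_2,\lambda_j)$-thin, with $\lambda_j\sqrt{Q_j}\to\lambda$. Let $j\to\infty$ and then $\theta_1\to\theta$ in (*4). We obtain
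$$\theta\Big(1+\frac{5\pi}{\sin(\theta'/2)}\Big)\ge c,$$
and therefore $\theta'\le C\theta$.

*Part 2: the curvature estimate.* Put $Q=R(p,t)$ and $L=t\sqrt Q$, with $t$ so large that $tQ\ge1$.

For the upper bound, let $U=B_0(p,L/2)$. Applying (*1) from $(p,t)$ to time $2t$ gives $R(\cdot,2t)\ge Q/4$ on $U$. By (T5), $\mathrm{vol}_{2t}U\le CL/Q\le CtL$. Then (*5) gives $V(L/2)\le CtL$, and volume comparison gives $V(L)\le CtL$.

For the lower bound, put $s=t/2$. The asymptotic cone is two-dimensional, so its unit ball is $a'$-wide for some $a'>0$. It is also the asymptotic cone of $g(s)$. By Toponogov's theorem applied to the rays from $p$, the ball $B_s(p,L)$ is $a'$-wide too.

By (*1), $R(\cdot,s)\le34Q$ on $B_s(p,2L)$. By (*8), the comparability of $D(s)$ with $R(p,s)^{-1/2}$, and (T2), we have $\ell(p,s)\ge cQ^{-1/2}$ for large $t$. The constant here is universal: since $\nu=0$, we have $D(s)<\sqrt s$ for large $s$, and the compactness argument above then uses only universal bounds.

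So (*6), with $\lambda=cQ^{-1/2}$ for a small $c$, gives
$$\mathrm{vol}_sB_s(p,L)\ge c\,a'Q^{-1/2}L^2=c\,a'\,tL.$$
By (*2), $B_s(p,L)\subset B_0(p,CL)$. Volumes decrease under the flow, so $V(CL)\ge c\,a'tL$. Volume comparison gives $V(L)\ge c_0\,tL$. ∎
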